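\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\W}{\mathcal W}
\newcommand{\I}{\mathcal I}
\newcommand{\RR}{\mathcal R}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Dom}{Dom}
\title[Reflectionless wires and non-ballistic transport]{Reflectionless wires and non-ballistic transport on the absolutely continuous spectrum of ergodic Schr\"odinger operators}
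\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the transport exponents compatible with absolutely continuous
spectrum for ergodic Schr\"odinger operators on $\Z^d$. For every $d\ge2$
and $1/d\le\beta<1$, we construct a bounded ergodic potential with an
interval of purely absolutely continuous spectrum whose mean position
moments of every order $r$ grow like $t^{r\beta}$. The bounds are two-sided
and involve no time average. In particular, Guarneri's lower bound is
attained. For $d\ge3$ and $\beta>1/d$ we also prescribe the scaling limit.
It can be taken from any self-similar process with stationary ergodic
increments that satisfies a symmetry and a tail condition. Gaussian limits
occur for all these exponents and are impossible for $\beta\le1/d$. The
potential guides the low-energy states along a single path of positive
density. A Newton iteration removes all backscattering, including that
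caused by tunnelling between distant parts of the path.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
In periodic and almost periodic media, absolutely continuous spectrum has
repeatedly been shown to come with ballistic motion. See \cite{AK} for
periodic potentials, \cite{Fil,Young,GS} for limit-periodic potentials,
\cite{Kach,GK} for quasi-periodic potentials, and \cite{KLSS,KPS} for higher
dimensions. The general theory gives much less. By the theorem of Guarneri,
Combes, and Last \cite{Gua,Last}, an absolutely continuous state on $\Z^d$
spreads at least like $t^{1/d}$ on time average. Does homogeneity of the
potential force anything faster? For the relation between spectral type and
ballistic motion, see \cite{Sim} and the survey \cite{DMY}.

We show that ergodicity forces nothing further. Every exponent between
$1/d$ and $1$ occurs. In dimensions three and higher, the limiting shape of
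the wave packet can be chosen as well.

\subsection{The ergodic class and main results}
An \emph{ergodic potential} is a bounded real random field $V$ on $\Z^d$
that is stationary and ergodic under translations. On $\ell^2(\Z^d)$ put
\[
 (H\psi)(x)=\sum_{y\sim x}\psi(y)+V(x)\psi(x),
\]
where $y\sim x$ denotes nearest neighbors. The density of states measure is
$N(\cdot)=\E\langle\delta_0,\mathbf1_{(\cdot)}(H)\delta_0\rangle$. We write
$|x|$ for the maximum norm, $X$ for the position operator, and
\[
 M_r(t)=\E\sum_x|x|^r|\langle\delta_x,e^{-itH}\delta_0\rangle|^2 .
\]
A compact interval $I$ of positive length is an \emph{absolutely continuous
band} if, almost surely, it is an isolated component of $\sigma(H)$ on which
$H$ is purely absolutely continuous.

\begin{theorem}[Prescribed exponent]\label{thm:exp}
Let $d\ge2$ and $1/d\le\beta<1$. There is an ergodic potential on $\Z^d$
with an absolutely continuous band such that, for every $r>0$ and all
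sufficiently large $t$,
\[
 c_rt^{r\beta}\le M_r(t)\le C_rt^{r\beta},\qquad 0<c_r<C_r<\infty .
\]
\end{theorem}

\begin{definition}[Admissible process]\label{def:adm}
A continuous random process $Z:\R\to\R^d$ with $Z(0)=0$ is
\emph{$\beta$-admissible} if its increments are stationary and ergodic,
$Z(a\,\cdot)$ has the law of $a^\beta Z$ for all $a>0$, the law of $Z(1)$ is
invariant under sign changes of the coordinates, and
$\E\exp(|Z(1)|^{a_0})<\infty$ for some $a_0>0$.
\end{definition}
Fractional Brownian motion of Hurst index $\beta$ is the basic example.

\begin{theorem}[Prescribed scaling limit]\label{thm:lim}
Let $d\ge3$ and $1/d<\beta<1$, and let $Z$ be $\beta$-admissible. There are
an ergodic potential with an absolutely continuous band $I$ and a constant
$c>0$ with the following properties. Put $D(E)=c/N'(E)$ on $I$ and $D(E)=0$
elsewhere. Then $D$ is bounded and is positive almost everywhere on $I$.
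For every bounded Borel function $f$ and every $\xi\in\R^d$,
\begin{equation}\label{eq:clt}
 \lim_{t\to\infty}\E\sum_xe^{i\xi\cdot x/t^\beta}
 |\langle\delta_x,e^{-itH}f(H)\delta_0\rangle|^2
 =\int\E e^{i\xi\cdot Z(D(E))}\,|f(E)|^2\,\dd N(E).
\end{equation}
For $0<r\le d$,
\begin{equation}\label{eq:mom}
 \lim_{t\to\infty}t^{-r\beta}M_r(t)=\E|Z(1)|^r\int_ID(E)^{r\beta}\,\dd N(E).
\end{equation}
For $\varphi,\chi\in C_c(\R^d)$, with convergence in $L^1(\Pp)$,
\begin{multline}\label{eq:hydro}
 t^{-d\beta}\sum_{x,y}\chi(x/t^\beta)\,
 |\langle\delta_x,e^{-itH}f(H)\delta_y\rangle|^2\,\varphi(y/t^\beta)\\
 \longrightarrow\iint\E\chi\bigl(y+Z(D(E))\bigr)\varphi(y)\,\dd y\;|f(E)|^2\,\dd N(E).
\end{multline}
\end{theorem}
The left side of \eqref{eq:hydro} contains no average over the potential.
It describes the evolution of a macroscopic initial density in one sample.
When $Z$ is Brownian motion, the limit is the heat flow with diffusion
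coefficient $D(E)/2$. The restriction $\beta>1/d$ is necessary.

\begin{proposition}[The threshold]\label{prop:thr}
Let $V$ be an ergodic potential on $\Z^d$. Suppose that $H$ is almost surely
purely absolutely continuous on a Borel set $I$ with $N(I)>0$. Let
$\beta>0$, and suppose that \eqref{eq:clt} holds for all $f$ supported in
$I$, with $Z(D(E))$ replaced by $D(E)^\beta Z_1$ for some random vector
$Z_1$ and some Borel function $D:I\to(0,\infty)$. Then $\beta\ge1/d$. If
$\beta=1/d$, then $\E|Z_1|^{-d}<\infty$, so $Z_1$ is not a centered Gaussian.
\end{proposition}

\subsection{Comparison with earlier work}
The closest result is that of Bellissard and Schulz-Baldes \cite{BSB}. From
Jacobi matrices with self-similar spectra they built three-dimensional
Hamiltonians with absolutely continuous spectrum and transport exponents
arbitrarily close to $1/3$. Theorem~\ref{thm:exp} concerns Schr\"odinger
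operators with ergodic potentials. It includes dimension two and the
endpoint $1/d$, and it determines all moments up to constants.

The idea of slowing a ballistic particle by coiling up a waveguide appears
in the spiral domains of Kiselev and Last \cite{KL}. Those domains have
Dirichlet walls and are not homogeneous. A stationary guide must have
positive density. If its walls have finite height, tunnelling then occurs at
a positive density of places, and in one dimension such a perturbation
normally produces localization. This is the main difficulty here.

For weak random potentials, diffusion has been derived on time scales tied
to the coupling \cite{ESY,BDH}. For time-dependent noise, see \cite{Sch}.
Our potentials are static but strongly correlated, and the case $\beta=1/2$
of Theorem~\ref{thm:lim} makes no assertion about independent potentials.

\subsection{Moment growth}
Let $\beta^+(r)$ and $\beta^-(r)$ be the upper and lower limits of
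$\log M_r(t)/(r\log t)$ as $t\to\infty$.

\begin{corollary}[The range of transport exponents]\label{cor:range}
Let $d\ge2$ and $r>0$. As $V$ ranges over the ergodic potentials with
$\sigma_{\rm ac}(H)\ne\emptyset$, the values of $\beta^+(r)$ form exactly the
interval $[1/d,1]$. Each value is attained by a potential for which
$\beta^+(r)=\beta^-(r)$ does not depend on $r$. For the potentials of
Theorems~\ref{thm:exp} and~\ref{thm:lim}, almost surely
$t^{-1}e^{itH}Xe^{-itH}\psi\to0$ for all $\psi\in\Dom(X)$.
\end{corollary}

\subsection{The normal form and the proof}
The potential is low along one bi-infinite path $\gamma$, the \emph{wire},
and high elsewhere. Every third site of $\gamma$ is a well. The lowest band
of $H$ is unitarily equivalent to a matrix $h$ indexed by the wells. We make
parts of $\gamma$ that are $n$ steps apart stay at distance at least of
order $(\log n)^2$. Then $h$ is a Jacobi matrix plus a small, rapidly
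decaying remainder. The central step is to adjust the potential on the wire
so that, for a large constant $\mu$,
\begin{equation}\label{eq:intro}
 h=\mu^{-2}(u+u^*),\qquad u\text{ orthogonal and close to the shift}.
\end{equation}
This identity excludes backscattering. It gives absolutely continuous
spectrum and a nonzero asymptotic velocity $Q$ along the wire. The position
at time $t$ is then close to $\gamma(3Qt)$, so transport is governed by the
shape of $\gamma$.

For Theorem~\ref{thm:exp}, a Peano curve with widening gaps suffices. For
Theorem~\ref{thm:lim}, we pack the wire into nested cubes. Confinement to a
cube spoils the prescribed law over a range of times. We therefore use
different scales in different places, so that at any given time only a
vanishing fraction of the wire is affected.

\subsection{Organization}
Section~\ref{sec:prelim} defines wires, and Section~\ref{sec:geom}
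constructs them. Section~\ref{sec:normal} proves the normal form and
computes the velocity. Section~\ref{sec:pot} builds the potential.
Section~\ref{sec:main} proves the results stated above, and
Section~\ref{sec:remarks} lists open questions. The appendices solve the
linearized equation and bound the motion outside the band.

\section{Preliminaries on stationary paths}\label{sec:prelim}
A random matrix is \emph{covariant} if translating the sample translates
both of its indices. For such matrices on $\Z^d$, put
\[
 \|A\|_{2,r}^2=\E\sum_x(1+|x|)^r|A(x,0)|^2,\qquad
 \|A\|_\W=\sum_ze^{|z|}\sup_x|A(x+z,x)| .
\]
Stationarity gives $\|A^*\|_{2,r}=\|A\|_{2,r}$. Hence multiplication on
either side by a uniformly bounded covariant operator is bounded for
$\|\cdot\|_{2,0}$. The norm $\|\cdot\|_\W$ is submultiplicative. If
$\|B\|_\W,\|B'\|_\W\le1$ almost surely, splitting $B$ and $B'$ into diagonals
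gives
\begin{equation}\label{eq:module}
 \|BAB'\|_{2,r}\le C_r\|A\|_{2,r}.
\end{equation}
We also use the \emph{ballistic upper bound}. If all iterated commutators of
a bounded self-adjoint $A$ with a coordinate operator are bounded, then
Duhamel's formula shows that the $k$th iterated commutator of $e^{-itA}$ is
$O(t^k)$ for $t\ge1$.

\begin{definition}[Wire]
A self-avoiding nearest-neighbor path $\gamma$ is \emph{separated} if
nonconsecutive vertices are never neighbors and
\begin{equation}\label{eq:sep}
 |s-s'|\le2\exp\bigl(|\gamma(s)-\gamma(s')|^{1/2}\bigr).
\end{equation}
A \emph{wire} is a random oriented bi-infinite separated path whose law is
stationary and ergodic under $\Z^d$. For $y\in\gamma$, let $\gamma_y(n)$ be
the displacement from $y$ to the $n$th vertex after $y$.
\end{definition}
Let $\Pp_0$ be the law conditioned on $0\in\gamma$. Moving the origin to the
next vertex is a bijection which is piecewise a translation, so it preserves
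$\Pp_0$. It is ergodic because there is only one path. The same is true in
every ergodic extension of the probability space.

A wire has \emph{order $(\beta,p)$}, where $\beta<1<p\beta$, if
\begin{equation}\label{eq:order}
 \E_0\max_{|k|\le n}|\gamma_0(k)|^p\le Cn^{p\beta}\qquad(n\ge1).
\end{equation}
Summing over the ranges $|n|\le2^kt$ then gives
\begin{equation}\label{eq:max}
 \sup_{t\ge1}\E_0\sup_n\Bigl(\frac{|\gamma_0(n)|}{t^\beta(1+|n|/t)}\Bigr)^p<\infty .
\end{equation}
Covering $[-Kt,Kt]$ by $O(K/\eta)$ intervals of length $2\eta t$ gives, for
$\eta\le K$ and large $t$,
\begin{equation}\label{eq:equi}
 \Pp_0\Bigl(\max_{\substack{|k|,|k'|\le Kt\\|k-k'|\le\eta t}}
 |\gamma_0(k)-\gamma_0(k')|>\e t^\beta\Bigr)\le CK\e^{-p}\eta^{p\beta-1}.
\end{equation}

For uniformly bounded stationary fields $F_t(y)$, write $F_t\rightsquigarrow a$
if, for every $\eta>0$, the average of $F_t$ over $[0,\eta t^\beta)^d\cap\Z^d$
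tends to $a$ in $L^1(\Pp)$. This implies $\E F_t(0)\to a$. It is unaffected by
errors that tend to zero in $L^1(\Pp)$. A wire \emph{follows $Z$} if there is
$\vartheta>0$ such that
\begin{equation}\label{eq:follow}
 G(y)\exp\bigl(i\xi\cdot\gamma_y(\lfloor\tau t\rfloor)/t^\beta\bigr)
 \rightsquigarrow\E G(0)\;\E e^{i\xi\cdot Z(\vartheta|\tau|)}
\end{equation}
for all $\xi\in\R^d$, $\tau\in\R$, and all bounded stationary fields $G$
vanishing off $\gamma$, defined on any ergodic extension. The next lemma is
a version of an observation of Eagleson \cite{Eag}.

\begin{lemma}\label{lem:eag}
It suffices to prove \eqref{eq:follow} for one field $G$ with $\E G(0)\ne0$.
\end{lemma}
\begin{proof}
By linearity it remains to treat fields of mean zero. By ergodicity along
the wire, these are $L^1$ limits of fields $F(y^+)-F(y)$, where $F$ is
bounded and $y^+$ is the successor of $y$. Sum by parts along the wire. The
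exponential changes by $O(t^{-\beta})$ in one step, and the boundary of the
cube has relative size $O(t^{-\beta})$.
\end{proof}

\section{The geometry of wires}\label{sec:geom}
\subsection{Stretched Peano curves}
\begin{proposition}\label{prop:peano}
Let $d\ge2$ and $1/d\le\beta<1$. There is a wire of order $(\beta,p)$ for
every $p>1/\beta$ such that $\Pp_0(|\gamma_0(n)|\ge c|n|^\beta)\ge c>0$ for
all $n$.
\end{proposition}
\begin{proof}
Put $\beta_1=\beta$ and $\beta_i=(1-\beta)/(d-1)\le\beta$ for $i\ge2$. Choose
directions $e(1),e(2),\ldots\in\{1,\ldots,d\}$ such that $i$ occurs
$\beta_in+O(1)$ times among the first $n$. A box of level $0$ is a point. A
box of level $n$ consists of three boxes of level $n-1$ stacked in direction
$e(n)$. Its Peano path traverses these in order, the middle copy being
reflected in all other coordinates. It joins two opposite corners.

Let $\ord$ be the $3$-adic valuation and $K$ a large integer. In every
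coordinate, stretch the gap between $x-1$ and $x$ to length $K(1+\ord x)^2$.
A stretched box of level $n$ has diameter $O(3^{\beta n})$. Its volume and
the length of its path are comparable to $3^n$.

We check separation. Two vertices on equal or consecutive stretched edges
have path distance equal to their $\ell^1$ distance, which is at most twice
their distance $z$. This is enough, since $z\le e^{\sqrt z}$. Otherwise the
edges are disjoint, and $K\nu^2\le z<K(\nu+1)^2$ for some $\nu\ge1$. Choose
one endpoint of each edge so that the two are closest in every coordinate.
No gap of valuation at least $\nu$ separates these endpoints. They therefore
lie in a common box of level $O(\nu)$ with all sides at least $3$. If the two
edges do not cross the same gap, each vertex is within $z$ of its chosen
endpoint. If they do, the gap is interior to the box, because the path enters
and leaves at corners that have no common face. In both cases the path
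distance is at most $KC^\nu$, with $C$ independent of $K$. This is at most
$e^{\sqrt K\nu}$ for large $K$.

The $k$th edge has stretched length at most $K(1+\ord k)^2$. If
$3^{\ell-1}<n\le3^\ell$, an arc of $n$ steps meets at most two boxes of level
$\ell$ and one edge between such boxes. The fraction of arcs meeting an edge
with $\ord k=i\ge\ell$ is $O((n+i^2)3^{-i})$. Hence the mean of
$(\diam)^p$ over the arcs of $n$ steps is $O(n^{p\beta})$.

Next choose $\ell$ with $e(\ell)=1$ and $10n\le3^\ell\le Cn$. From any vertex
in the first third of a box of level $\ell$, a bounded number of jumps of $n$
steps leads to the last third, at distance at least $cn^\beta$. Hence a fixed
fraction of all $n$-step increments have size at least $c'n^\beta$.

View the stretched path of level $M$ from a uniform point of its box, and
take a weak limit point as $M\to\infty$. The limit is stationary and is
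nonempty with positive probability. By \eqref{eq:sep}, a nonempty limit
configuration is a single path, which is almost surely bi-infinite. Almost
surely it is covered by congruent copies of the level-$M$ path, up to a
fraction tending to zero as $M\to\infty$. The two estimates therefore hold in
almost every nonempty ergodic component. Choose one such component.
\end{proof}

The rest of this section proves the following result. The construction is a
form of cutting and stacking, a method used to prescribe limit laws in
\cite{BD}.

\begin{proposition}\label{prop:wire}
Let $d\ge3$ and $1/d<\beta<1$, and let $Z$ be $\beta$-admissible. There is a
wire that follows $Z$ and has order $(\beta,p)$ for some $p>d$.
\end{proposition}

\subsection{Filling a box along a prescribed path}
Since $\beta>1/d$, we can choose
\[
 d<p<\frac{d-1}{1-\beta},\qquad\max\{1/\beta,d-1\}<\alpha<d,
\]
and then a power of two $q\ge16d/(1-\beta)$ with
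\begin{equation}\label{eq:q}
 (1+1/q)\bigl(1+p(1-\beta)\bigr)<d,\qquad1+1/q<d\beta .
\end{equation}
Put
\[
 \begin{gathered}
 r_j=2^{q^j},\quad w_j=r_j^{1/2},\quad b_j=r_j+w_j,\quad
 \rho_j=r_j^{1/q},\quad\delta_j=\rho_j^{-(d-\alpha)/4},\\
 g_m=q^{4m},\qquad\I_m=\{j\in\Z:\sqrt m\le j<m\}.
 \end{gathered}
\]
We only use $j\ge j_*$, with $j_*$ large. For $j\in\I_m$, both $g_m$ and
$\log r_m$ are then smaller than any fixed positive power of $\rho_j$.

Fix $j\in\I_m$ and drop the index $j$. Let $1\le v\le r^d$, and let
$L_1,\ldots,L_d$ be multiples of $\rho$ with $r_m/(2m)\le bL_i\le r_m$. Put
\[
 k_*=\Bigl\lfloor(1-\delta)\prod_iL_i\Bigr\rfloor,\qquad
 A=\lceil r^{d\beta/(1-\beta)}\rceil .
\]
Let $Z^A$ be the linear interpolation of $Z$ between the points of $Av\Z$.
On the torus $\prod_i\R/2L_i\Z$, set
\[
 \widetilde Y_k=\widetilde Y_0+b^{-1}Z^A(kv)+B(k),\qquad0\le k<k_* .
\]
Here $\widetilde Y_0$ is uniform, $B$ is a $d$-dimensional fractional
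Brownian motion of index $\beta$, and $\widetilde Y_0,Z,B$ are independent.
The small term $B$ serves only to spread the points evenly. Let $Y_k$ be the
image of $\widetilde Y_k$ under the folding of the torus onto
$\prod_i[0,L_i]$.

Let $\mathcal F_k$ be generated by $\widetilde Y_0$, by $Z$, and by the white
noise up to time $k$ in the moving-average representation of $B$ \cite{MVN}.
Given $\mathcal F_k$, the vector $B(k+i)$ is Gaussian with covariance
$ci^{2\beta}$ times the identity. Put $L=\min_iL_i$, so that
$\max_iL_i\le L\log L$, and put $i_0=\lceil(L\log^2L)^{1/\beta}\rceil\le CL^\alpha$.
The conditional density of $\widetilde Y_{k+i}$ is at most
$C(i^{-d\beta}+L^{-d})$. For $i\ge i_0$, its Fourier series shows that it is
uniform up to a factor $1+O(1/L)$. Thus, if $\Lambda$ is a union of at most
$2^d$ cubes of side $\lambda\in[1,L]$, with normalized volume $\pi_\Lambda$,
\begin{equation}\label{eq:green}
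 \begin{gathered}
 i_0\pi_\Lambda+\sum_{i=0}^{i_0}\Pp(\widetilde Y_{k+i}\in\Lambda\mid\mathcal F_k)\le C\lambda^\alpha,\\
 \Pp(\widetilde Y_{k+i}\in\Lambda\mid\mathcal F_k)=\pi_\Lambda(1+O(1/L))\qquad(i\ge i_0).
 \end{gathered}
\end{equation}

\begin{lemma}[Filling a box]\label{lem:fill}
With probability at least $1/2$, there are distinct points
$y_k\in\Z^d\cap\prod_i[0,L_i)$, $0\le k<k_*$, such that $|y_k-Y_k|\le\rho$ and
$|y_{k+1}-y_k|\le3\rho$.
\end{lemma}
\begin{proof}
Since $(Av)^\beta\le A$, the tail condition gives
$\Pp(|Y_{k+1}-Y_k|>\rho)\le C\exp(-\rho^{c})$. Cut the box into blocks of side
$\rho$. We show that a given block is unlikely to contain more than $\rho^d$
of the points $Y_k$. Let $\Lambda$ be its preimage in the torus.

Cut time into epochs of length $i_0$, and let $F$ count the visits to
$\Lambda$ in one epoch. Let $\mathcal G$ be the field $\mathcal F_k$ at the
start of the preceding epoch. For the first two epochs, take $\mathcal G$
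trivial and use that each $\widetilde Y_k$ is uniform. Let
$G=C\rho^\alpha$ be the bound in \eqref{eq:green}. Ordering the visits, as in
Khasminskii's lemma, gives
$\E(F^n\mid\mathcal G)\le n!\,G^{n-1}\E(F\mid\mathcal G)$. For
$\theta=\delta/(10G)$ it follows that
\[
 \E(e^{\theta F}\mid\mathcal G)\le\exp\bigl(\theta(1+\delta/5)\E(F\mid\mathcal G)\bigr).
\]
We have $\pi_\Lambda k_*\le(1-\delta)\rho^d$ and
$\pi_\Lambda i_0\le C\delta^4\rho^d$. Hence the total number $F'$ of visits in
the epochs of one parity satisfies
$\E e^{\theta F'}\le\exp(\theta(1-\delta/2)\rho^d/2)$. Therefore
$\Pp(F'>\rho^d/2)\le\exp(-c\delta^{-2})$.

There are at most $r_m^d$ steps and blocks, so a union bound applies. On the
good event, assign to each $Y_k$ its own lattice point in the same block.
\end{proof}
From now on we condition on this event. This at most doubles the expectation
of a nonnegative random variable.

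\subsection{Beads and cables}
A \emph{bead of level $m$} is a separated path in $[0,r_m]^d$ from the center
of the face $x_1=0$ to the center of the face $x_1=r_m$. At distance less
than $w_m$ from the boundary, it must consist only of its straight initial
and final segments. Some of its vertices are \emph{marked}. For
$j_*\le m<j_*^2$, take the straight segment and mark its midpoint.

Let $m\ge j_*^2$, and suppose that the random bead of each level $j<m$ has a
nonrandom number $v_j$ of marks. Put $g=g_m$. Cut $[w_m,r_m-w_m]^d$ by
hyperplanes $x_1\in g\Z$ into slabs indexed by $\I_m$, with widths equal up to
$g$. In slab $j$, place a box $\prod_i[0,b_jL_i]$, translated by a vector of
$g\Z^d$, whose faces are at distance between $w_m$ and $2w_m$ from those of
the slab. Call it a box of \emph{type $(m,j)$}. Apply Lemma~\ref{lem:fill}
with $v=v_j$. In the coordinates of the box, put an independent bead of level
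$j$ in each cube $by_k+[w,b]^d$.

We join consecutive beads by \emph{cables} made of edges of the lattice
$g\Z^d$. A \emph{color} is a number $a\in g\Z\cap[2g,w-2g]$. Its grid is the
union of the axis-parallel lines through $(a,\ldots,a)+b\Z^d$. Each point of
the grid has at least $d-1$ coordinates congruent to $a$ modulo $b$. The
grids therefore miss the cubes, and they are disjoint because $d\ge3$. Give
each index $k$ a color, with different colors whenever $k\ne k'$ and
$|y_k-y_{k'}|\le10\rho$. This requires at most $(21\rho)^d$ colors, far fewer
than are available.

To connect the exit of a bead to a grid of color $a$, increase $x_1$ by $g$,
and then lower $x_2,\ldots,x_d$ in turn to the value $a$ in their cell. At the
entrance, decrease $x_1$ by $g$ and do the same. These connectors are
pairwise disjoint. Since $g$ and $w-g$ are not colors, a connector meets the
grids only at its endpoint. The $k$th cable consists of the two connectors
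and a shortest path between them in the grid of its color. It has length
$O(\rho r)$, and distinct cables are disjoint.

Use two further colors to lead the first entrance and the last exit along
grid lines to the two faces of the slab. Join the slabs to each other, and to
the initial and final segments, by shortest paths of $g\Z^d$ within these
faces. We call these $O(m)$ connections \emph{long cables}. Each has length
$O(r_m)$.

The resulting path is separated. For two vertices of one sub-bead this holds
by induction. For vertices at distance at least $g$ it holds because
$(r_m+1)^d\le e^{\sqrt g}$. In the remaining case, both vertices lie on cables
or on straight end segments, hence on edges of $g\Z^d$ traversed by the path.
These edges are equal or consecutive, so the path distance is the $\ell^1$
distance.

The sub-beads' cubes fill a fraction $1-O(\delta_j)$ of slab $j$, and
$\sum_j\delta_j<\infty$. By induction,
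\begin{equation}\label{eq:density}
 cr_m^d\le v_m\le r_m^d .
\end{equation}
In particular, $\rho_jb_j=o(v_j^\beta)$ by \eqref{eq:q}.

Follow a uniform point of a large cube down through the nested sub-beads. At
level $m$ it is \emph{lost}, meaning that it lies in no cube of a sub-bead,
with probability $O(\delta_{\lceil\sqrt m\rceil})$. These probabilities are
summable.

\begin{lemma}[Each level is rare]\label{lem:rare}
For $\ell\ge j_*^2$, the cubes of level $\ell$ fill a fraction at most
$C/\ell$ of a cube of any higher level.
\end{lemma}
\begin{proof}
Let $f_m$ be this fraction at level $m$. Then $f_\ell=1$ and
$f_m\le|\I_m|^{-1}\sum_{\ell\le j<m}f_j$. Since
$|\I_i|^{-1}=i^{-1}+O(i^{-3/2})$, we obtain
\[
 \sum_{\ell\le j\le m}f_j\le\prod_{\ell<i\le m}(1+|\I_i|^{-1})\le Cm/\ell .
\]
Substitute this in the bound for $f_m$.
\end{proof}

\subsection{The limiting wire}
\begin{proof}[Proof of Proposition~\ref{prop:wire}]
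\emph{Step 1: convergence and ergodicity.}
Let $F$ be a local function of the oriented edges and marks. Let $\bar F_m$ be
the average of its translates over the cube of level $m$, and put
$a_m=\E\bar F_m$. The decomposition into independent sub-beads shows that the
variance of $\bar F_m$ tends to zero and that
\[
 a_m=|\I_m|^{-1}\sum_{j\in\I_m}a_j+O(\delta_{\lceil\sqrt m\rceil}).
\]
The set $\I_{m+1}$ is obtained from $\I_m$ by adding $m$ and, if $m$ is a
square, removing $\sqrt m$. Thus $a_{m+1}-a_m=O(\delta_{\lceil\sqrt m\rceil})$,
with an additional $O(1/m)$ at squares. So $a_m$ converges to a limit $a$.
The bead of level $M$, seen from a uniform point of its cube, therefore
converges in law to a stationary configuration.

Up to a fraction tending to zero as $\ell\to\infty$, a cube of very high
level is covered by disjoint cubes with levels in $[\ell,\ell^2]$. On each of
them the average of $F$ is close to $a$ in mean. Hence, in the limit law,
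averages of $F$ over large cubes tend to $a$ in $L^1$. This proves ergodicity.
By \eqref{eq:density} and \eqref{eq:sep}, the limit is a wire whose marks have
density $\lim v_j/r_j^d>0$.

\emph{Step 2: moments.}
We bound the expected sum of $(\diam)^p$ over the arcs of $n$ steps in a bead
of level $M$, divided by $r_M^d$. Assign each arc to the smallest bead
containing it. The straight beads contribute $O(1)$. Every other arc meets a
cable of its bead, whose level we call $m$. We use the inequality
\begin{equation}\label{eq:cable}
 (n+l)\min\{n,l\}^p\le2\,l^{1+p(1-\beta)}n^{p\beta}.
\end{equation}
With $l=Cr_m$, it shows that arcs meeting long cables contribute at most
$Cn^{p\beta}\sum_mm\,r_m^{1+p(1-\beta)-d}$. This series converges.

The remaining arcs lie in one slab, say slab $j$. If $n\le v_j$, such an arc
meets at most three sub-beads. Use \eqref{eq:cable} with $l=C\rho_jr_j$. These
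arcs contribute at most
$Cn^{p\beta}\sum_jr_j^{-d}(\rho_jr_j)^{1+p(1-\beta)}$, and the series converges
by \eqref{eq:q}.

If $n>v_j$, the arc meets at most $n/v_j+3$ sub-beads. We have
$\E|b_j(Y_{k+i}-Y_k)|^p\le C(iv_j)^{p\beta}$. Since $p\beta>1$, dyadic
chaining gives the same bound for the maximum over shorter lags. So these
arcs contribute at most $Cn^{p\beta}$ times the relative volume of their box.
The boxes with $v_j<n\le v_m$ are pairwise disjoint. Finally, all beads with
$v_m<n$ contribute at most $C\sum_{v_m<n}r_m^p\le Cn^{p/d}$. Letting
$M\to\infty$ proves \eqref{eq:order}.

\emph{Step 3: reduction to one box.}
By Lemma~\ref{lem:eag}, we may take $G$ to be the indicator of the marks.
After rescaling, we may take $t=n$ integer and $\tau=\pm1$. The two signs are
treated alike, so let $\tau=1$. Put $\vartheta=\Pp_0(0\text{ is marked})$.

Choose $\ell$ with $r_\ell\le n<r_{\ell+1}$. Call a box of type $(m,j)$
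\emph{good} if $j\le\ell-2$ and $m\ge\ell+2$. By Lemma~\ref{lem:rare}, the good
boxes fill all but $o(1)$ of a cube of level $M\ge\ell+2$ as $n\to\infty$. In a
good box, $j\ge\sqrt\ell$ and $r_j\le n^{1/q^2}$, and all sides exceed $n^4$.

Let $R_k$ be the diagonal sign matrix given by the derivative of the folding
map at $\widetilde Y_k$. If $y$ is a mark of the $k$th sub-bead of a good box,
then, outside an expected fraction $o(1)$ of all marks,
\begin{equation}\label{eq:approx}
 \gamma_y(n)=R_k\bigl(Z(kv+\vartheta n)-Z(kv)\bigr)+o(n^\beta).
\end{equation}
Indeed, by the ergodic theorem the next $n$ steps contain $(\vartheta+o(1))n$
marks. They end at or next to a sub-bead of index $k+(\vartheta+o(1))n/v$. The
maximal bound of Step~2 controls the error in this index. The rounding error
$O(\rho b)$, the interpolation error of order $(Av)^\beta$, and the
contribution of $B$, of order $b(n/v)^\beta$, are all $o(n^\beta)$. A fold is
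met with probability $o(1)$, because $\widetilde Y_k$ is uniform.

\emph{Step 4: local averages.}
Let $\Lambda'$ be a cube of side $\eta n^\beta$ placed uniformly in a good box.
The preimage of $b^{-1}\Lambda'$ in the torus consists of $2^d$ cubes
$\Lambda_R$ of side $\lambda=\eta n^\beta/b\to\infty$, one for each sign matrix
$R$. By \eqref{eq:approx}, the average over $\Lambda'$ in \eqref{eq:follow}
differs by $o(1)$ in mean from
\[
 \frac v{b^d\lambda^d}\sum_R\sum_{k<k_*}\mathbf1_{\Lambda_R}(\widetilde Y_k)\,\zeta_{k,R},
 \qquad\zeta_{k,R}=e^{i\xi\cdot R(Z(kv+\vartheta n)-Z(kv))/n^\beta}.
\]
To prove its convergence in $L^1$, we may remove the conditioning of
Lemma~\ref{lem:fill}. Given $Z$, the variance is $O(\lambda^{\alpha-d}+1/L)$ by
\eqref{eq:green}, and the mean is
\[
 \bigl(\E G(0)+o(1)\bigr)\,2^{-d}\sum_R\frac1{k_*}\sum_{k<k_*}\zeta_{k,R}.
\]
After scaling time by $n$, the last average runs over a grid of mesh
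$v/n\to0$ and length $k_*v/n\to\infty$. By continuity and ergodicity of the
increments, it tends in $L^1$ to
$\E e^{i\xi\cdot RZ(\vartheta)}=\E e^{i\xi\cdot Z(\vartheta)}$.
\end{proof}

\section{A reflectionless normal form}\label{sec:normal}
On $\ell^2(\Z)$, let $S$ be the position operator, let $T\delta_s=\delta_{s+1}$,
and put $\partial A=[S,A]$. Write $A^{(n)}$ for the part of $A$ on the diagonal
$s-s'=n$. In this section, $J$ and $K$ denote symmetric tridiagonal matrices.

\subsection{Removing the backscattering}
We solve for a counterterm, as in the inverse constructions of Craig and
P\"oschel \cite{Craig,Pos}. Their normal form is diagonal, whereas ours is
$u+u^*$. The iteration uses Moser's analytic smoothing \cite{Moser}.

\begin{proposition}[Normal form]\label{prop:normal}
There is an integer $\kappa_1$ with the following property. For each
$\e_0\in(0,1/4)$ there is $\e>0$ such that the following holds. Let $\RR$ be
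a holomorphic matrix-valued function of complex $J$ with $\|J\|<1/2$. Suppose
that $\RR(J)$ is real symmetric for real $J$, and that
\[
 |\RR(J)(s,s')|\le\e(1+|s-s'|)^{-\kappa_1}.
\]
Then there are a real $J$ and a real orthogonal $u$ such that
\begin{equation}\label{eq:normal}
 \begin{gathered}
 T+T^*+J+\RR(J)=u+u^*,\\
 \|J\|+\sum_n(1+|n|)^2\|(u-T)^{(n)}\|\le\e_0 .
 \end{gathered}
\end{equation}
The map $\RR\mapsto(J,u)$ is Borel and commutes with translations of $\Z$.
\end{proposition}

For $0<a\le1$, put $\|A\|_a=\sup_{|x|\le a}\|e^{xS}Ae^{-xS}\|$. This norm is
submultiplicative, and Cauchy's estimate gives
$\|\partial^kA\|_{a/2}\le C_ka^{-k}\|A\|_a$. The next lemma is proved in
Appendix~\ref{app:lin}.

\begin{lemma}[The linearized equation]\label{lem:lin}
There are an integer $\kappa\ge3$ and $\e_1,C>0$ with the following property.
Let $0<a\le1$, and let $u$ be real orthogonal with
$\|\partial^k(u-T)\|_a\le\e_1$ for $0\le k\le\kappa+1$. Let $\mathcal L$ be a
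linear map into the real symmetric matrices such that
\[
 \|\mathcal LK\|_a+\sum_n(1+|n|)^\kappa\|(\mathcal LK)^{(n)}\|\le\e_1\|K\| .
\]
For every real symmetric $M$ with $\|M\|_a<\infty$, there are a real $K$ and a
real antisymmetric $A$ with
\[
 M+K+\mathcal LK=Au-u^*A,\qquad\|K\|+\|A\|_a\le Ca^{-\kappa-2}\|M\|_a .
\]
The solution is Borel in the data and commutes with translations.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:normal}]
Put $\kappa_1=2\kappa+6$ and $a_j=2^{-j}$. Let $\RR_j$ be the part of $\RR$ on
the diagonals $|n|\le2^j$. For $\|J\|\le1/4$, the map $\RR_j$ and its first
two derivatives are $O(\e)$ in both norms of Lemma~\ref{lem:lin}, with
$a=a_j$. Also
$\|\RR_{j+1}(J)-\RR_j(J)\|_{a_{j+1}}\le C\e2^{-(2\kappa+5)j}$.

Start from $J_0=0$ and $u_0=T$, and put
\[
 E_j=T+T^*+J_j+\RR_j(J_j)-u_j-u_j^*,\qquad e_j=\|E_j\|_{a_j}.
\]
Apply the lemma to $u_j$, $M=E_j$, and $\mathcal L=\RR_j'(J_j)$. Set
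$J_{j+1}=J_j+K$ and $u_{j+1}=e^Au_j$. The linear terms cancel, so
\[
 e_0\le C\e,\qquad e_{j+1}\le C2^{(2\kappa+4)j}e_j^2+C\e2^{-(2\kappa+5)j}.
\]
For small $\e$, induction gives $e_j\le C\e2^{-(2\kappa+5)j}$ and
\[
 \|J_{j+1}-J_j\|+\max_{k\le\kappa+1}\|\partial^k(u_{j+1}-u_j)\|_{a_{j+1}}\le C\e4^{-j}.
\]
Thus the hypotheses of the lemma persist and the iteration converges. The
limit satisfies $\|J\|+\|u-T\|+\|\partial^4(u-T)\|\le C\e$, which gives
\eqref{eq:normal}.
\end{proof}

\subsection{The velocity along the wire}
The relation between velocity and the reciprocal density of states appears
for quasi-periodic operators in \cite{Kach,GK}. The first step below is a
form of Kato's positive commutator argument \cite{Kato}.

\begin{proposition}\label{prop:vel}
Let $u$ be a real orthogonal matrix, covariant over an ergodic $\Z$-action,
that satisfies the bound in \eqref{eq:normal} with $\e_0$ small. Put
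$h_0=u+u^*$. Almost surely, $\delta_0$ is cyclic for $u$, and its spectral
measure is $\varrho(\theta)\,\dd\theta/2\pi$ with $1/2\le\varrho\le4/3$.
There is a nonrandom bounded function $Q$ on the circle such that
\[
 |Q(e^{i\theta})|=c/n_0(2\cos\theta),\qquad c>0,
\]
where $n_0$ is the density of the mean spectral measure of $h_0$. For every
bounded continuous $F$ and every random vector $\phi$,
\begin{equation}\label{eq:vel}
 \langle e^{-ith_0}\phi,F(S/t)e^{-ith_0}\phi\rangle\longrightarrow
 \langle\phi,F(Q(u))\phi\rangle\quad\text{in probability}.
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1: the spectrum.}
Put $W=u^*Su-S$. For small $\e_0$ we have $\|W-1\|\le1/4$, and hence
\begin{equation}\label{eq:drift}
 \|\partial u^n-nu^n\|\le|n|/4 .
\end{equation}
Let $\Pi_s$ be the projection onto the sites greater than $s$. The matrix
$u^*\Pi_su-\Pi_s$ differs from the projection onto $\delta_s$ by
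$u^*[\Pi_s,u-T]+(u-T)^*[\Pi_s,T]$. The absolute values of the entries of this
difference have sum at most $C\e_0\le1/4$. Put
$m_s=\sum_{-k\le n<k}|(u^n\psi)(s)|^2$. Telescoping and Cauchy--Schwarz give
\[
 \bigl|m_s-\|\Pi_su^k\psi\|^2+\|\Pi_su^{-k}\psi\|^2\bigr|\le\tfrac14\sup_{s'}m_{s'} .
\]
Hence $m_s\le\frac43\|\psi\|^2$. For finitely supported $\psi$,
\eqref{eq:drift} and Chebyshev's inequality show that
$\|(1-\Pi_0)u^k\psi\|^2$ and $\|\Pi_0u^{-k}\psi\|^2$ are at most
$\|\psi\|^2/16+o(1)$. Therefore
\[
 \tfrac12\|\psi\|^2\le\sum_{n\in\Z}|\langle u^n\delta_0,\psi\rangle|^2\le\tfrac43\|\psi\|^2,
\]
and this extends to all $\psi$. So $\delta_0$ is cyclic, and its spectral
measure has a density $\varrho$ with values in $\{0\}\cup[1/2,4/3]$.

\emph{Step 2: conserved quantities.}
Let $\mathcal K$ be the Hilbert space of covariant matrices with norm
$\|\cdot\|_{2,0}$. Left and right multiplication by $u$ are commuting unitaries
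$\mathsf L,\mathsf R$ on $\mathcal K$. The commutator with $h_0$ equals
$(\mathsf L-\mathsf R)(1-(\mathsf L\mathsf R)^{-1})$.

The second factor is injective. Indeed, if $A$ has finitely many diagonals,
then \eqref{eq:drift} gives
\[
 \|(\partial-2n)(u^nAu^n)\|_{2,0}\le\tfrac n2\|A\|_{2,0}+\|\partial A\|_{2,0}.
\]
So the part of $u^nAu^n$ on the diagonals $|s-s'|\le n$ has norm at most
$\|A\|_{2,0}/2+o(1)$. By density this holds for all $A\in\mathcal K$, and
$uAu=A$ forces $A=0$.

By the mean ergodic theorem,
$W_t=t^{-1}\int_0^te^{irh_0}We^{-irh_0}\,\dd r$ therefore converges in
$\mathcal K$ to the projection $\overline W$ of $W$ onto
$\ker(\mathsf L-\mathsf R)$. This limit commutes with $u$ and satisfies
$\|\overline W-1\|\le1/4$. By cyclicity, it is multiplication by a real
function $\mathfrak w(\theta)$, which we set equal to zero where $\varrho=0$.
As an element of $L^2(\dd\theta)$, the function $\mathfrak w$ is measurable in
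the sample and translation invariant. Hence it is nonrandom.

\emph{Step 3: identification.}
The functional $A\mapsto\E A(0,0)$ is a trace, and $\partial u=uW$. For
$n\ge1$,
\[
 0=\E(\partial u^n)(0,0)=n\,\E(u^nW)(0,0)=n\,\E(u^n\overline W)(0,0).
\]
Thus $\mathfrak w\,\E\varrho$ is a positive constant. In particular,
$\varrho>0$ almost everywhere. Since $u$ is real, $\varrho$ is even, and
$n_0(2\cos\theta)=\E\varrho(\theta)/(2\pi|\sin\theta|)$. Finally,
\[
 t^{-1}(e^{ith_0}Se^{-ith_0}-S)=-i(uW_t-W_tu^*)\longrightarrow Q(u),
 \qquad Q(e^{i\theta})=2\mathfrak w(\theta)\sin\theta,
\]
in $\mathcal K$. Every sequence of times has a subsequence along which
$t^{-1}e^{ith_0}Se^{-ith_0}$ converges almost surely on all finitely supported
vectors. These form a common core, so \eqref{eq:vel} follows from
\cite[Theorems VIII.25 and VIII.20]{RS}.
\end{proof}

\section{The potential attached to a wire}\label{sec:pot}
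Let $\gamma$ be a wire. Choose uniformly one of the three classes of vertices
modulo $3$. Call its elements \emph{wells} and write them as $\gamma(3n)$.
Let $z_1,\ldots,z_d$ be stationary $\{0,1\}$-valued sequences made of
alternating runs, whose lengths are independent and satisfy
$\Pp(\text{length}\ge k)=e^{1-\sqrt k}$. Put
\[
 c(x)=2+\sum_{i=1}^d2^{i-1}z_i(x_i).
\]
These labels will trap the states outside the band. Pass to an ergodic
component of the joint law. The laws of $\gamma$ and of each $z_i$ are ergodic,
so they are unchanged in almost every component.

Let $\mu$ be large. Given $J$, put $a_n=1+J(n,n+1)$ and $c_n=c(\gamma(3n+1))$,
and define
\begin{equation}\label{eq:V}
 \begin{aligned}
 V(\gamma(3n+1))&=V_n'=c_n\mu,\\
 V(\gamma(3n+2))&=V_n''=(1+\mu^2/a_n)/(c_n\mu),\\
 V(\gamma(3n))&=\mu^{-2}\bigl(J(n,n)+a_nV_n''+a_{n-1}V_{n-1}'\bigr),\\
 V(x)&=c(x)\mu^4\qquad(x\notin\gamma).
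 \end{aligned}
\end{equation}
We regard matrices on the wells either as matrices on $\Z$ or, after extension
by zero, as matrices on $\Z^d$.

\begin{proposition}[Reduction to the wire]\label{prop:red}
For small $\e_0$ and large $\mu$, there is a covariant real $J$ with the
following properties. The operator $H$ has the absolutely continuous band
$I=[-2\mu^{-2},2\mu^{-2}]$. There is a covariant isometry $U$ from
$\ell^2(\text{wells})$ onto the range of $P=\mathbf1_I(H)$, with
$\|U\|_\W\le C$. The matrix $h=U^*HU$ has the form \eqref{eq:intro}, where $u$
and $J$ obey the bound in \eqref{eq:normal}. All the commutators
$\partial^kh$ are uniformly bounded.
\end{proposition}
\begin{proof}
Let $\|J\|<1/2$, with complex entries allowed. All estimates below are in
$\|\cdot\|_\W$. Split $H$ into blocks $H_{ij}$, where the index $0$ refers to
the wells. The two sites between consecutive wells form a block with inverse
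\[
 \begin{pmatrix}V_n'&1\\1&V_n''\end{pmatrix}^{-1}
 =\frac{a_n}{\mu^2}\begin{pmatrix}V_n''&-1\\-1&V_n'\end{pmatrix}.
\]
Expand $H_{11}^{-1}$ in the bonds that have an endpoint off the wire. This
gives $H_{11}^{-1}=O(\mu^{-1})$, and the terms involving a site off the wire
sum to $O(\mu^{-4})$. By \eqref{eq:V},
\[
 \Sigma:=H_{00}-H_{01}H_{11}^{-1}H_{10}=\mu^{-2}(T+T^*+J)+O(\mu^{-4}).
\]
The graph of a matrix $\Gamma$ is invariant under $H$ if
\[
 \Gamma=-H_{11}^{-1}H_{10}+H_{11}^{-1}\Gamma\tilde h,\qquad
 \tilde h=H_{00}+H_{01}\Gamma .
\]
The contraction principle gives a solution $\Gamma=O(\mu^{-1})$ that is
holomorphic in $J$. Then $\tilde h=\Sigma+H_{01}H_{11}^{-1}\Gamma\tilde h$, so
$\tilde h=\Sigma+O(\mu^{-4})$. Put $G=1+\Gamma^{\mathsf T}\Gamma=1+O(\mu^{-2})$
and $U=\binom1\Gamma G^{-1/2}$. Then $HU=Uh$, where
\[
 h=G^{1/2}\tilde hG^{-1/2}=\mu^{-2}\bigl(T+T^*+J+\RR(J)\bigr),\qquad
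 \RR(J)=O(\mu^{-2}).
\]
For real $J$, the map $U$ is an isometry and $h$ is real symmetric. On the
orthogonal complement of its range, $H$ is similar to
$H_{11}-H_{10}\Gamma^{\mathsf T}$. Its spectrum there has modulus at least
$c\mu$.

By \eqref{eq:sep}, $|\RR(J)(n,n')|\le C_k\mu^{-2}(1+|n-n'|)^{-k}$ for every
$k$. For large $\mu$, choose $J$ by Proposition~\ref{prop:normal}. Conditioned
on a well at the origin, the shift to the next well is measure preserving and
ergodic. Proposition~\ref{prop:vel} therefore shows that $h$ is purely
absolutely continuous with spectrum $I$.
\end{proof}

We fix this potential. It is bounded, and it is ergodic because it is a factor
of an ergodic system. The following estimate is proved in
Appendix~\ref{app:trap}.

\begin{lemma}[Trapping outside the band]\label{lem:trap}
For every $r>0$, $\|e^{-itH}(1-P)\|_{2,r}\le t^{o(1)}$ as $t\to\infty$.
\end{lemma}

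\section{Proofs of the main results}\label{sec:main}
\subsection{From the wire to the lattice}
Let the wire have order $(\beta,p)$. For a well $y$, number the wells so that
$y$ has index $0$, and put $\phi_t^y=e^{-ith}f(h)\delta_0$. Let $\nu_y$ be the
spectral measure of $\mu^{-2}Q(u)$ in the vector $f(h)\delta_0$. Set
$\phi_t^y=0$ and $\nu_y=0$ if $y$ is not a well.

For $f=1$, the ballistic upper bound gives
$\sum_n(1+|n|/t)^p|\phi_t^y(n)|^2\le C$. With \eqref{eq:max}, this yields
$\|e^{-ith}\|_{2,p}^2\le Ct^{p\beta}$ for $e^{-ith}$ as a matrix on $\Z^d$.
Since $e^{-itH}=Ue^{-ith}U^*+e^{-itH}(1-P)$, inequality \eqref{eq:module} and
Lemma~\ref{lem:trap} give
\begin{equation}\label{eq:upper}
 M_r(t)\le Ct^{r\beta}\qquad(0<r\le p,\ t\ge1).
\end{equation}

Let $\chi_k$ be the piecewise linear partition of unity with nodes $k\eta$,
$k\in\Z$. For every bounded Lipschitz function $F$, \eqref{eq:vel} and
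\eqref{eq:equi} imply
\begin{multline}\label{eq:nodes}
 \lim_{\eta\to0}\limsup_{t\to\infty}\E\Bigl|
 \sum_nF\bigl(t^{-\beta}\gamma_y(3n)\bigr)|\phi_t^y(n)|^2\\
 -\sum_k\nu_y(\chi_k)F\bigl(t^{-\beta}\gamma_y(\lfloor3k\eta t\rfloor)\bigr)\Bigr|=0 .
\end{multline}
Indeed, insert $\sum_k\chi_k(n/t)=1$ in the first sum. By \eqref{eq:vel}, the
mass outside a fixed bounded range of $n/t$ tends to zero, and
$\sum_n\chi_k(n/t)|\phi_t^y(n)|^2\to\nu_y(\chi_k)$. Within this range,
\eqref{eq:equi} allows us to replace $n$ by $k\eta t$ on the support of
$\chi_k(\cdot/t)$.

\subsection{Prescribed exponents}
\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Use the wire of Proposition~\ref{prop:peano}. The upper bounds follow from
\eqref{eq:upper}. For the lower bounds, take $f=1$ and $F(x)=\min\{|x|,1\}$ in
\eqref{eq:nodes}. Since $\varrho\ge1/2$ and $Q\ne0$ almost everywhere, there is
a nonrandom $c>0$ such that the nodes with $|k\eta|\ge c$ carry
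$\nu_y$-mass at least $c$, for every well $y$ and all small $\eta$. Every
vertex of the wire is within one step of a well. The lower bound of
Proposition~\ref{prop:peano} therefore gives
\[
 \liminf_{t\to\infty}\E\sum_nF\bigl(t^{-\beta}\gamma_0(3n)\bigr)|\phi_t^0(n)|^2>0 .
\]
Hence $\|e^{-ith}\|_{2,r}^2\ge c_rt^{r\beta}$ for large $t$. Apply
\eqref{eq:module} to $e^{-ith}=U^*e^{-itH}U$.
\end{proof}

\subsection{Prescribed scaling limits}
\begin{proof}[Proof of Theorem~\ref{thm:lim}]
Use the wire of Proposition~\ref{prop:wire}. By the trace property, the
restriction of $N$ to $I$ is the mean spectral measure of $h$ multiplied by
the density of the wells. Put
\[
 D(E)=3\vartheta\mu^{-2}|Q(e^{i\theta})|\qquad\text{for }E=2\mu^{-2}\cos\theta .
\]
By Proposition~\ref{prop:vel}, this function has the stated properties.

Let $B_t=e^{-itH}f(H)$ and $B_t'=e^{-ith}f(h)$. Write
$\mathsf a(A)=e^{i\xi\cdot X/t^\beta}Ae^{-i\xi\cdot X/t^\beta}$ and
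\[
 F_t(y)=\bigl(B_t^*\mathsf a(B_t)\bigr)(y,y)
 =\sum_xe^{i\xi\cdot(x-y)/t^\beta}|B_t(x,y)|^2 .
\]
We have $\|\mathsf a(U)-U\|\to0$. In the norm $\|\cdot\|_{2,0}$, the
automorphism $\mathsf a$ changes $f(H)$ by $o(1)$, by dominated convergence.
It changes $e^{-itH}(1-P)$ by $o(1)$, by Lemma~\ref{lem:trap}. Hence, in this
norm,
\[
 B_t^*\mathsf a(B_t)=UB_t'^*\mathsf a(B_t')U^*+|f|^2(H)(1-P)+o(1).
\]
By the ergodic theorem, the diagonal of the second term averages to
$\int_{\R\setminus I}|f|^2\,\dd N$. For a cube $\Lambda$, the trace norm of
$[\mathbf1_\Lambda,U]$ is $O(|\partial\Lambda|)$. We may therefore drop $U$ and
$U^*$ when averaging the diagonal of the first term. What remains is
\[
 \bigl(B_t'^*\mathsf a(B_t')\bigr)(y,y)
 =\sum_ne^{i\xi\cdot\gamma_y(3n)/t^\beta}|\phi_t^y(n)|^2 .
\]
Apply \eqref{eq:nodes}, then \eqref{eq:follow} with $G(y)=\nu_y(\chi_k)$, and
let the mesh of the nodes tend to zero. The result is
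\begin{equation}\label{eq:final}
 F_t\rightsquigarrow\int\E e^{i\xi\cdot Z(D(E))}\,|f(E)|^2\,\dd N(E).
\end{equation}
Taking expectations proves \eqref{eq:clt}. By L\'evy's continuity theorem and
\eqref{eq:upper} with $p>d$, we obtain \eqref{eq:mom}.

If $\chi(x)=\int e^{i\xi\cdot x}\hat\chi(\xi)\,\dd\xi$ is a Schwartz function,
the left side of \eqref{eq:hydro} equals
\[
 \int\hat\chi(\xi)\,t^{-d\beta}\sum_ye^{i\xi\cdot y/t^\beta}\varphi(y/t^\beta)F_t(y)\,\dd\xi .
\]
Split the sum into cubes of side $\eta t^\beta$, use \eqref{eq:final}, and let
$\eta\to0$. Dominated convergence in $\xi$ gives \eqref{eq:hydro}. A general
$\chi$ is a uniform limit of Schwartz functions.
\end{proof}

\subsection{The threshold and the range of exponents}
\begin{proof}[Proof of Proposition~\ref{prop:thr}]
We refine Guarneri's counting argument. Let $\varrho_{xy}(E)$ be the density on
$I$ of the spectral measure of the pair $\delta_x,\delta_y$. Then
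$|\varrho_{x0}|^2\le\varrho_{xx}\varrho_{00}$ and $\E\varrho_{00}=N'$. Choose
$I'\subset I$ with $N(I')>0$ on which $N'\le K$, and put
\[
 I_R=\Bigl\{E\in I':\sum_{|x|<R}\varrho_{xx}(E)\le2K(2R)^d\Bigr\}.
\]
Let $\psi=\mathbf1_{I'}(H)\delta_0$ and $\psi_R=\mathbf1_{I_R}(H)\delta_0$. The
ergodic theorem and dominated convergence give $\E\|\psi-\psi_R\|^2\to0$. By
Plancherel's theorem,
\[
 \int_\R\|\mathbf1_{|x|<R}\,e^{-itH}\psi_R\|^2\,\dd t
 =2\pi\sum_{|x|<R}\int_{I_R}|\varrho_{x0}|^2\,\dd E\le CKR^d .
\]
Substitute $t=\tau R^{1/\beta}$ and take expectations. Weak convergence and
Fatou's lemma give
\[
 \int_{I'}\int_0^\infty\Pp\bigl((\tau D(E))^\beta|Z_1|<1\bigr)\,\dd\tau\,\dd N(E)
 \le CK\lim_{R\to\infty}R^{d-1/\beta}.
\]
The left side equals $\E|Z_1|^{-1/\beta}\int_{I'}D^{-1}\,\dd N>0$. Both
assertions follow.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:range}]
If $\sigma_{\rm ac}(H)\ne\emptyset$, then $\delta_0$ has a nonzero absolutely
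continuous part with positive probability. For such a vector, the $r$th moment
averaged over $[0,t]$ is at least $ct^{r/d}$ for large $t$ \cite{Last}. Fatou's
lemma gives $\beta^+(r)\ge1/d$, and the ballistic upper bound gives
$\beta^+(r)\le1$. Theorem~\ref{thm:exp} and the potential $V=0$ attain all these
values.

For the last assertion, choose $t_k=k^A$ with $\sum_kt_k^{2\beta-2}<\infty$.
Then $t_k^{-1}\|Xe^{-it_kH}\delta_y\|\to0$ almost surely, for every $y$. The
operator $e^{itH}Xe^{-itH}-X$ is Lipschitz in $t$ in norm, and
$t_{k+1}/t_k\to1$. The convergence therefore extends to all times and to all of
$\Dom(X)$.
\end{proof}

\section{Remarks and open questions}\label{sec:remarks}
\begin{remark}[The plane]
For $d=2$ and $\beta=1/2$, Theorem~\ref{thm:exp} gives diffusive growth of all
moments together with absolutely continuous spectrum. By
Proposition~\ref{prop:thr}, the heat kernel cannot be the scaling limit on the
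absolutely continuous spectrum of any ergodic potential in the plane. We do not
know whether planar Gaussian limits occur for $\beta>1/2$. Our cables need a
third dimension in order to pass each other.
\end{remark}

\begin{remark}[The class of potentials]
Our potentials take large values and are not almost periodic. Their absolutely
continuous spectrum is one isolated band. It remains open whether the same
exponents occur when the entire spectrum is absolutely continuous. In view of
\cite{GS,KLSS}, it is also natural to ask whether a limit-periodic potential in
dimension $d\ge2$ can have absolutely continuous spectrum and zero asymptotic
velocity.
\end{remark}

\appendix
\section{The linearized equation}\label{app:lin}
\begin{proof}[Proof of Lemma~\ref{lem:lin}]
Put $\Phi B=u^*Bu^*$. For $u=T$, this map moves the diagonal $n$ to the
diagonal $n-2$. For every $n\in\Z$, we have $M-\Phi^nM=(1-\Phi)B$ with
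$\|B\|\le|n|\,\|M\|$. We use these identities to move $M$ to the diagonals $0$
and $1$.

\emph{Step 1: decompositions.}
A matrix has \emph{range $r$} if its entries vanish for $|s-s'|>r$. For
$\varphi\in C_c^\infty(\R)$, let $\varphi(\partial/r)G$ be the matrix with
entries $\varphi((s-s')/r)G(s,s')$. By Fourier inversion, its norm is at most
$C_\varphi\|G\|$. If $\varphi$ vanishes near $0$, its norm is also at most
$C_{\varphi,k}r^{-k}\|\partial^kG\|$. A fixed smooth dyadic partition of unity
thus gives a decomposition $G=\sum_{i\ge0}G^{[i]}$ \emph{at scale $r$}, where
$G^{[i]}$ has range $2^ir$ and
\[
 \|G^{[0]}\|\le C_0\|G\|,\qquad
 \|G^{[i]}\|\le C_\kappa(2^ir)^{-\kappa-1}\|\partial^{\kappa+1}G\|\quad(i\ge1).
\]
Constants denoted by $C_0$ do not depend on $\kappa$. A countable list of
matrices $M_i$ with assigned ranges $r_i\ge1$ has \emph{cost}
$\sum_ir_i^\kappa\|M_i\|$.

\emph{Step 2: halving the cost.}
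Let $M$ have range $r\ge100$. Use a fixed smooth cutoff to write $M=M_++M_-$,
where $\|M_\pm\|\le C_0\|M\|$ and $M_\pm$ is supported on the diagonals in
$\pm[-r/4,r]$. Put $n=\lfloor3r/16\rfloor$ and replace $M_\pm$ by
$\Phi^{\pm n}M_\pm$. We have
\[
 \Phi^nM_+=G\,(T^{-n}M_+T^{-n})\,G',\qquad G=u^{-n}T^n,\quad G'=T^nu^{-n},
\]
and the middle factor has range $0.7r$. Each of $G,G'$ is a product of $n$
orthogonal matrices, namely translates of $u^*T$. Leibniz's rule therefore
bounds their derivatives of order $\kappa+1$ by $C_\kappa\e_1n^{\kappa+1}$.
Decompose $G$ and $G'$ at scale $r/20$. The term with indices $(0,0)$ has range
$0.8r$. Any other term $(i,i')$ has range $2^{i+i'}r$ and norm at most
$C_\kappa\e_12^{-(\kappa+1)(i+i')}\|M\|$. Treat $M_-$ in the same way. The new
list has cost at most
\[
 (C_0\,0.8^\kappa+C_\kappa\e_1)\,r^\kappa\|M\| .
\]

If $r<100$, take each diagonal $Y$ of $M$ and choose $|n|\le50$ so that
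$T^{-n}YT^{-n}$ lies on the diagonal $0$ or $1$. Set this matrix aside, and
decompose $\Phi^nY-T^{-n}YT^{-n}$ at scale $1$. The new list has cost at most
$C_\kappa\e_1\|M\|$. Fix $\kappa$ large and then $\e_1$ small, so that in both
cases the cost is at least halved.

\emph{Step 3: the counterterm.}
Start with the list of diagonals of a general $M$, and repeat Step~2
indefinitely. The matrices set aside, and the matrices $B$ above, are summable
in norm. We obtain
\[
 M=K_0+(1-\Phi)B_0,\qquad\|K_0\|\le C\sum_n(1+|n|)^\kappa\|M^{(n)}\| .
\]
Here $K_0$ is bidiagonal, $B_0$ is a norm limit of matrices of finite range,
and both are linear in $M$. If $M$ is real symmetric, average this identity
with its transpose. This gives
\[
 M=\Psi M+Au-u^*A,\qquad\Psi M=\tfrac12(K_0+K_0^*),\quad
 A=\tfrac12(B_0u^*-uB_0^*).
\]
After decreasing $\e_1$, solve $K=-\Psi(M+\mathcal LK)$ by a Neumann series.
Apply the last identity to $M+\mathcal LK$. Then $M':=M+K+\mathcal LK$ equals
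$Au-u^*A$. Since $\|M^{(n)}\|\le e^{-a|n|}\|M\|_a$, we have
$\|K\|+\|M'\|_a\le Ca^{-\kappa-1}\|M\|_a$.

\emph{Step 4: decay of $A$.}
The matrix $Tu^*$ is orthogonal, and $\|\partial(Tu^*)\|_a\le1/2$. Hence
\[
 \|e^{-aS}ue^{aS}\|=\|e^{aS}u^*e^{-aS}\|\le e^{-a}(1+a/2)\le e^{-a/2}.
\]
So $\Phi^nB\to0$ entrywise as $n\to\pm\infty$ if $B$ has finite range. The same
holds for norm limits of such matrices, in particular for $B=Au$. From
$M'=(1-\Phi)B$ we obtain, entrywise,
\[
 B=\sum_{n\ge0}\Phi^nM'=-\sum_{n\ge1}\Phi^{-n}M' .
\]
The first series bounds $\|e^{aS}Be^{-aS}\|$ by $2a^{-1}\|M'\|_a$, and the second
gives the same bound for $\|e^{-aS}Be^{aS}\|$. By the three-lines theorem,
$\|A\|_a\le C\|B\|_a\le Ca^{-\kappa-2}\|M\|_a$. Every operation above is given by
a fixed formula that commutes with translations.
\end{proof}

\section{Trapping outside the band}\label{app:trap}
\begin{proof}[Proof of Lemma~\ref{lem:trap}]
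Long runs of the labels act as barriers, as in \cite{SS}. For small $\e_0$, the
values of $V$ off the wells form finitely many clusters, located near $c\mu$,
$\mu/c$, and $c\mu^4$ for $2\le c\le2^d+1$. The clusters are separated from
each other, and from the values at the wells, by a fixed multiple of $\mu$.
Thus $1-P$ is the sum of the Riesz projections belonging to the clusters.

Fix one such projection $P'$, and let $\Omega$ be the set of sites where $V$
lies in its cluster. Let $H'$ be obtained from $H$ by setting $V=0$ on
$\Omega$. On a contour around the cluster, Neumann series bound both resolvents
in $\|\cdot\|_\W$. The contour encloses no spectrum of $H'$, so
\[
 P'=\frac1{2\pi i}\oint(z-H)^{-1}(H-H')(z-H')^{-1}\,\dd z .
\]
Hence $\|P'\|_\W\le C$ and
$\|\mathbf1_\Lambda P'\|\le Ce^{-\operatorname{dist}(\Lambda,\Omega)}$ for every
set $\Lambda$. The constants may now depend on $\mu$.

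Fix a coordinate $i$. The cluster determines a symbol such that every site of
$\Omega$ is within distance $1$ of a site $x$ at which $z_i(x_i)$ equals that
symbol. Let $r\ge1$, $t\ge2$, and $k=\lceil(r+1)\log t\rceil$. Let
$a_-<0<a_+$ be the centers of the nearest runs of the other symbol that have
length at least $2k+6$ and lie entirely on one side of $0$. The number of
preceding runs is dominated by a geometric variable of mean $O(e^{C\sqrt k})$,
and the run lengths have all moments. Therefore
$\E|a_\pm|^r\le C_re^{C_r\sqrt k}=t^{o(1)}$.

Put $\psi_\tau=e^{-i\tau H}P'\delta_0$, and let $\Pi$ be the projection onto
$\{x_i\notin(a_-,a_+)\}$. Then $\|\Pi\psi_0\|\le Ce^{-k}$. The commutator
$[H,\Pi]$ is supported at distance at least $k$ from $\Omega$, so
$|\frac{\dd}{\dd\tau}\|\Pi\psi_\tau\|^2|\le Ce^{-2k}$. By the ballistic upper
bound,
\[
 \langle\psi_t,|X_i|^r\psi_t\rangle
 \le\max|a_\pm|^r+\||X_i|^r\psi_t\|\,\|\Pi\psi_t\|
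 \le\max|a_\pm|^r+Ct^{r+1/2}e^{-k}.
\]
Take expectations, and sum over the coordinates and the clusters.
\end{proof}

\end{document}
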